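\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}

\title{A Tight Time-Space Tradeoff for Monotone Computation of Reachability in Directed Layered Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reachability in an $n$-vertex directed graph can be decided in polynomial time and $n/2^{\Omega(\sqrt{\log n})}$ space. Whether $O(n^{1-\epsilon})$ space suffices has been open since 1992. We settle this question for monotone computation. Every monotone circuit of width $S\le n/\log^3 n$ that decides reachability in layered graphs has size $2^{\Omega(\log^2(n/S))}$. This is tight up to the constant in the exponent and a factor polynomial in $n$. So the least width of a polynomial size monotone circuit for reachability is $n/2^{\Theta(\sqrt{\log n})}$, and monotone $\mathsf{NL}$ is not contained in monotone $\mathsf{SC}$.

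The lower bound continues to hold if each unit of memory stores a real number and each step may ask an undirected connectivity query of polynomial size.
\end{abstract}

\section{Introduction}

The reachability problem asks whether a directed graph contains a path from a vertex $s$ to a vertex $t$. It is complete for $\mathsf{NL}$, already for layered graphs, while its undirected version is in $\mathsf{L}$ \cite{Rei08}. Breadth first search solves it quickly using linear space. Savitch's algorithm \cite{Sav70} uses $O(\log^2 n)$ space but $n^{O(\log n)}$ time. It is not known whether reachability is in $\mathsf{SC}$, that is, in polynomial time and polylogarithmic space simultaneously. Wigderson \cite{Wig92} asked whether polynomial time is compatible even with space $O(n^{1-\epsilon})$ for some $\epsilon>0$. The best algorithm is still that of Barnes, Buss, Ruzzo and Schieber \cite{BBRS98}. With space $S$ it runs in time $n^{O(1)}2^{O(\log^2(n/S))}$, which is polynomial for $S=n/2^{O(\sqrt{\log n})}$. Recent work has obtained the same bound with most of the space catalytic \cite{CDKMR26}.

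Planarity helps a great deal. Polynomial time and $\tilde O(\sqrt n)$ space suffice for planar graphs \cite{AKNW14}, and $O(n^{1/4+\epsilon})$ space for grid graphs \cite{JT19}. Chakraborty and Tewari \cite{CT17} showed that $O(n^\epsilon)$ space suffices for layered planar graphs, for every $\epsilon>0$. Their result is the starting point of this paper. We ask what remains of it when planarity is dropped.

Lower bounds for this problem are known in restricted models. Tompa \cite{Tom82} proved that two standard transitive closure algorithms have no implementation in polynomial time and small space. Later work studied automata that move pebbles along the edges of the input graph \cite{CR80,BE98}. For one such model, the NNJAG, Edmonds, Poon and Achlioptas \cite{EPA99} proved a tradeoff matching \cite{BBRS98}. The memory of these automata is tied to the graph: they accept only by moving a pebble to $t$.

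Another line of work restricts the computation to be monotone and lets the memory hold arbitrary monotone functions of the input. Karchmer and Wigderson \cite{KW90} proved that monotone circuits for reachability need depth $\Omega(\log^2 n)$. Grigni and Sipser \cite{GS92,GS95} studied monotone space, measured by circuit width, and separated monotone logarithmic space from monotone $\mathsf{NC}^1$. Potechin \cite{Pot17} proved that monotone switching networks, a reversible analogue of space, need size $n^{\Omega(\log n)}$ for directed reachability. These results leave Wigderson's question open for monotone circuits. The depth bound gives only $S\log T=\Omega(\log^2 n)$ for width $S$ and size $T$, and depth can give no more, since reachability has monotone circuits of depth $O(\log^2 n)$. To our knowledge, even polynomial size together with width $O(\log n)$ had not been ruled out.

\subsection*{Our Contribution}

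We determine the monotone tradeoff. The lower bound holds for \emph{monotone programs} (Definition \ref{def:program}). Such a program has $S$ real registers. In each step it asks one query and applies an arbitrary nondecreasing map to the registers and the answer. In a \emph{plain} program a query reads one edge of the input. In general a query of \emph{order} $Q$ is an undirected connectivity question on $Q$ nodes, whose wires are switched on by input edges or by the registers. Monotone circuits of width $S$ are a special case of plain programs with $S+2$ registers.

\begin{theorem}
\label{thm:main}
Fix a positive integer $c$. Let $n$ be sufficiently large and let $1\le S\le n/\log^3 n$. Every monotone program with $S$ registers and queries of order at most $n^c$ that decides reachability in $n$-vertex directed layered graphs takes at least
\[
2^{\frac{1}{200}\log^2(n/S)}
\]
steps.
\end{theorem}

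The algorithm of \cite{BBRS98} can be made monotone, and so the bound is tight.

\begin{theorem}
\label{thm:upper}
There is a constant $C$ such that for $C\log n\le S\le n/\log^3 n$, reachability in arbitrary $n$-vertex directed graphs has monotone circuits of width at most $S$ and size $n^{O(1)}2^{O(\log^2(n/S))}$.
\end{theorem}

\begin{corollary}
\label{cor:width}
Polynomial size monotone circuits for directed reachability need width $n/2^{O(\sqrt{\log n})}$, and width $n/2^{\Omega(\sqrt{\log n})}$ suffices. Width $n^{1-\epsilon}$ requires size $n^{\Omega(\epsilon^2\log n)}$. In particular monotone $\mathsf{NL}$ is contained neither in monotone $\mathsf{SC}$ nor in the monotone logarithmic space of Grigni and Sipser.
\end{corollary}

Plain programs can decide reachability in layered grid graphs with $O(n^\epsilon)$ registers and polynomially many steps (Proposition \ref{prop:grid}). Thus the bound of \cite{CT17} for these graphs is achievable in our model, whereas without planarity the model needs $n^{1-o(1)}$ registers.

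For plain programs, the proof does not use the directions of the edges.

\begin{theorem}
\label{thm:undirected}
For plain programs, the bound of Theorem \ref{thm:main} also holds for reachability in undirected layered graphs.
\end{theorem}

Hence polynomial size monotone circuits of width $n^{1-\epsilon}$ cannot simulate polynomial size monotone switching networks. This is also why we allow connectivity queries in Theorem \ref{thm:main}. With them the undirected problem takes one step, and the directed problem is still hard. We stress that Wigderson's question for unrestricted algorithms remains open. Our theorems also do not subsume \cite{EPA99}, whose automata are not monotone.

The proof compares the run of the program on a single path with its runs on cuts, as in \cite{KW90}. We define what it means for a register to remember a vertex of the path, and call this event a \emph{pivot}. The main new step, Lemma \ref{lem:joint}, shows that for a random path pivots in distinct layers satisfy a product bound, as if they were independent rare events. This holds for any registers at any times. We then divide the time and the layers recursively and show that a short program must produce an improbable set of pivots.

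Several ingredients come from earlier work. Discarding thin sets of negative inputs and counting minimal patterns follows Razborov's approximation method \cite{Raz85}, in the form developed for robust sunflowers \cite{Ros14,ALWZ21} and dag-like lifting \cite{GGKS20,LMMPZ22}. Monotone real computation was introduced in \cite{Pud97}. Recursive subdivision of time appears in \cite{BE98,EPA99} and, for resolution, in \cite{BBI16}. To handle connectivity queries we use a design for the induction principle, as in Buss and Pitassi \cite{BP98}, in the spirit of Potechin's invariants. We prove every lemma that we use.

Section \ref{sec:prelim} defines the model and proves two auxiliary lemmas. Section \ref{sec:lower} proves Theorems \ref{thm:main} and \ref{thm:undirected}. Section \ref{sec:upper} proves Theorem \ref{thm:upper} and Corollary \ref{cor:width}.

\section{Preliminaries}
\label{sec:prelim}

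Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. Vectors are compared coordinatewise. A graph on a fixed vertex set, with fixed $s$ and $t$, is given by one Boolean variable for each possible edge. It is \emph{layered} if its vertices are partitioned into $V_0,V_1,\dots$ and every edge goes from some $V_i$ to $V_{i+1}$.

A \emph{monotone circuit} is a sequence of AND and OR gates of fan-in two. The operands of a gate are input variables, constants or earlier gates. Its \emph{size} is the number of gates. Its \emph{width} is the largest number of gates that, at some point of the sequence, have been computed and are still needed. Input variables can be read repeatedly and do not count towards the width. Monotone logarithmic space and monotone $\mathsf{SC}$ consist of the functions with polynomial size monotone circuits of logarithmic and polylogarithmic width respectively. Monotone $\mathsf{NL}$ consists of the functions with polynomial size monotone nondeterministic branching programs. It contains directed reachability.

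\subsection{Monotone Programs and Their Properties}

\begin{definition}[Monotone Program]
\label{def:program}
A \emph{monotone program} with $S$ registers and $T$ steps has an initial vector $r_0\in\R^S$ and, for each $j\in[T]$, the following two objects.
\begin{enumerate}
\item A \emph{query}: an undirected multigraph with a start node and an end node. Each of its \emph{wires} is labelled by an edge variable or by a nondecreasing function $\R^S\to\{0,1\}$. The number of nodes is the \emph{order} of the query.
\item An \emph{update} $F_j:\R^S\times\{0,1\}\to\R^S$ that is nondecreasing in each of its $S+1$ arguments.
\end{enumerate}
On input $G$, put $r_0(G)=r_0$. A wire of query $j$ is \emph{on} if its label is an edge of $G$, or a function with value $1$ at $r_{j-1}(G)$. The answer $b_j(G)$ is $1$ if the wires that are on connect the start node to the end node, and $0$ otherwise. Then $r_j(G)=F_j(r_{j-1}(G),b_j(G))$. The program accepts if the first coordinate of $r_T(G)$ is at least $1$. It is \emph{plain} if every query is a single wire labelled by an edge variable.
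\end{definition}

The model is nonuniform, and neither the precision of the registers nor the complexity of the updates is limited. A monotone circuit of size $T$ and width $S$ gives a plain program with $S+2$ registers and $O(T)$ steps: load the input variables of a gate into two spare registers, then take a minimum or a maximum.

A \emph{layered grid graph} is a subgraph of the square grid with all edges pointing north or east. The next proposition is a monotone form of the bound of \cite{CT17} for these graphs. It is not needed for the lower bound.

\begin{proposition}
\label{prop:grid}
For every $\epsilon>0$, reachability in $n$-vertex layered grid graphs is decided by a plain program with $O(n^\epsilon)$ registers and polynomially many steps.
\end{proposition}

\begin{proof}
Let the grid be $[N]\times[N]$, and identify a vertex on an antidiagonal with its first coordinate. Two paths cannot exchange their order without meeting. So the pointwise minimum of two paths between the same antidiagonals is again a path.

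To decide whether $u$ reaches $v$, take $k+1$ nearly evenly spaced antidiagonals from that of $u$ to that of $v$. Here $k$ is the smaller of $\lceil n^\epsilon\rceil$ and the distance between these two. Let $R_i$ be the reachability relation from the $(i-1)$-th to the $i$-th of them. It is closed under coordinatewise minimum. Start with $p_0=u$, $p_k=v$ and $p_i=1$ for all other $i$. In one round, for each $i$ in turn, replace $(p_{i-1},p_i)$ by the least pair of $R_i$ that is at least $(p_{i-1},p_i)$, or by $(N+1,N+1)$ if there is none. The numbers never decrease, so they are stable after $(k+1)N$ rounds. If a path from $u$ to $v$ exists, they never exceed its positions. Conversely, stable values with $p_0\le u$ and $p_k\le v$ describe such a path.

To find the least pair, set two accumulators to $N+1$ and try all pairs $(u',v')$. Decide membership in $R_i$ recursively. If it holds, and $p_{i-1}\le u'$ and $p_i\le v'$, replace the accumulators by their minima with $u'$ and $v'$. If we store the negatives of all positions, then these operations and the final test are nondecreasing. The recursion ends at adjacent antidiagonals, where one edge is read. It has depth $O(1/\epsilon)$, and each level uses $O(k)$ registers and polynomially many calls.
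\end{proof}

\subsection{Two Auxiliary Lemmas}

The first is a weak and elementary form of the spread lemma of \cite{ALWZ21}.

\begin{lemma}
\label{lem:spread}
Let $\rho$ and $L$ be positive integers and $K=2\rho L$. Let $\calH$ be a nonempty family of subsets of a finite set, all of the same size $b\le L$. Suppose that every nonempty set $\sigma$ is contained in at most $|\calH|K^{-|\sigma|}$ members of $\calH$. Then a uniformly random subset contains no member of $\calH$ with probability at most $2^{-\rho/2}$.
\end{lemma}

\begin{proof}
First pick each element independently with probability $p=1/(2\rho)$, and let $Z$ count the members of $\calH$ that are picked entirely. For independent uniform $H,H'\in\calH$,
\[
\frac{\mathbb{E}[Z^2]}{\mathbb{E}[Z]^2}
=\mathbb{E}\big[p^{-|H\cap H'|}\big]
\le \mathbb{E}_H\sum_{\sigma\subseteq H}p^{-|\sigma|}\Pr_{H'}[\sigma\subseteq H']
\le\Big(1+\frac1{pK}\Big)^b\le e .
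\]
So $\Pr[Z>0]\ge 1/e$. The union of $\rho$ independent samples contains each element with probability at most $1/2$, so it can be coupled to lie inside a uniformly random subset. It contains no member with probability at most $(1-1/e)^\rho\le2^{-\rho/2}$.
\end{proof}

The second is a form of the degree lower bound for the induction principle \cite{BP98}. For a signed measure $\Lambda$ on a cube, write $\Lambda(f)=\sum_z\Lambda(z)f(z)$.

\begin{lemma}
\label{lem:design}
For every $h\ge0$ there is a signed measure $\Lambda_h$ on $\{0,1\}^{2^{h+1}}$ with the following properties.
\begin{enumerate}
\item It has total mass $1$ and is supported on strings that begin with $1$ and end with $0$.
\item If $f$ depends on at most $h$ coordinates, and for some $i$ it vanishes unless $(z_i,z_{i+1})=(1,0)$, then $\Lambda_h(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_0$ be the point mass at $10$. A constant function that vanishes somewhere is zero, so both properties hold. Let $\mathbf 0$ and $\mathbf 1$ be the point masses at the two constant strings of length $2^{h+1}$, and put
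\[
\Lambda_{h+1}=\Lambda_h\otimes\mathbf 0+\mathbf 1\otimes\Lambda_h-\Lambda_h\otimes\Lambda_h .
\]
The first property is immediate. Let $f$ and $i$ be as in the second property for $h+1$. If the pair $(i,i+1)$ straddles the middle, its values in the three terms are $00$, $11$ and $01$, so all terms vanish on $f$.

Suppose the pair lies in the left half. Then the second term vanishes on $f$. If $f$ does not depend on the right half, the first and third terms cancel. Otherwise $f$ depends on at most $h$ coordinates of the left half. Fixing the right half and using induction shows that the first and third terms both vanish. A pair in the right half is treated in the same way, with the first and second terms exchanged.
\end{proof}

\section{The Lower Bound for Layered Graphs}
\label{sec:lower}

Fix a program with $S$ registers, $T$ steps and queries of order at most $Q=n^c$ that decides reachability in layered graphs. Put
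\[
w=2c+2,\qquad \ell=2^{2w+1},\qquad L=\ell\,2^d .
\]
The positive integers $d$, $m$ and $M$, with $mL+2\le n$, will be chosen at the end. Section \ref{sec:test} defines the inputs that we examine, Section \ref{sec:pivots} bounds the probability of pivots, and Section \ref{sec:analysis} applies this bound to the program.

\subsection{The Test Graphs}
\label{sec:test}

Take layers $V_0=\{s\}$, $V_1,\dots,V_L$ of $m$ vertices each, and $V_{L+1}=\{t\}$. Any remaining vertices are isolated. For $x\in X=V_1\times\dots\times V_L$, let $P_x$ be the graph consisting of the single path $s=x_0,x_1,\dots,x_L,x_{L+1}=t$. The program accepts $P_x$.

Let $Y$ be the set of $0$-$1$ colourings $y$ of $V_1\cup\dots\cup V_L$, with the uniform probability measure. We always put $y(s)=1$ and $y(t)=0$. The graph $G_y$ has all edges $(u,v)\in V_i\times V_{i+1}$, $0\le i\le L$, except those with $y(u)=1$ and $y(v)=0$. The program rejects $G_y$.

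A \emph{pattern} is a string $\tau\in\{0,1\}^L$, extended by $\tau_0=1$ and $\tau_{L+1}=0$. Write $y(x)$ for the pattern $(y(x_1),\dots,y(x_L))$. If $y(x)=\tau$, then the edge $(x_i,x_{i+1})$ of $P_x$ is missing from $G_y$ exactly when $(\tau_i,\tau_{i+1})=(1,0)$.

A \emph{partial path} is a subset of $V_1\cup\dots\cup V_L$ with at most one vertex in each layer. We also regard $x\in X$ as a partial path. A colouring $y$ \emph{agrees with $\tau$ on} a partial path $\alpha$ if $y(v)=\tau_i$ for all $i$ and all $v\in\alpha\cap V_i$.

We record the runs of the program on the graphs $G_y$ by functions $Y\to\{0,1,\dots,m^L\}$, which we call \emph{observables}. There are two kinds. Let $r_{j,a}(G)$ be the content of register $a$ at time $j$, for $0\le j\le T$. Define
\[
g_{j,a}(y)=|\{x'\in X: r_{j,a}(P_{x'})\le r_{j,a}(G_y)\}|,\qquad
\theta_{j,a}(x)=|\{x'\in X: r_{j,a}(P_{x'})\le r_{j,a}(P_x)\}| .
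\]
The functions $g_{j,a}$ are the \emph{register observables}. They replace real values by ranks, and satisfy
\begin{equation}
\label{eq:rank}
r_{j,a}(P_x)>r_{j,a}(G_y)\iff \theta_{j,a}(x)>g_{j,a}(y).
\end{equation}
For each node $\nu$ of query $j$, the \emph{node observable} $g'_{j,\nu}(y)$ is $1$ if, in the run on $G_y$, the wires that are on connect $\nu$ to the start node. Otherwise it is $0$. Altogether there are at most $(T+1)(S+Q)$ observables.

A \emph{class} is a set of the form
\[
\{y\in Y: g(y)=\gamma,\ y\text{ agrees with }\tau\text{ on }\alpha\},
\]
where $g$ is an observable, $\gamma$ a value, $\tau$ a pattern and $\alpha$ a partial path. The number of classes is at most
\[
N=(T+1)(S+Q)(m^L+1)(2m+1)^L .
\]
Define
\[
\eta=\frac{1}{2^{L+1}N},\qquad \rho=\lceil 2\log(1/\eta)\rceil,\qquad K=2\rho L,\qquad \delta=\frac{2LK}{m}.
\]
Our choice of parameters will ensure that
\begin{equation}
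\label{eq:params}
8M^2L\,2^\ell S\,\delta\le1
\qquad\text{and}\qquad
Q\,(\ell\,2^\ell\delta)^w\le\frac1{4M^2}.
\end{equation}
We assume these inequalities until then. In particular $\delta\le1$.

\begin{lemma}
\label{lem:clean}
There is a set $Y^*\subseteq Y$ whose intersection with every class is empty or has measure greater than $\eta$. Moreover, for every $\alpha$ and $\tau$, some $y\in Y^*$ agrees with $\tau$ on $\alpha$.
\end{lemma}

\begin{proof}
Start with $Y^*=Y$. While some class meets $Y^*$ in a nonempty set of measure at most $\eta$, delete that set from $Y^*$. Each class is used at most once, so the total measure deleted is at most $N\eta<2^{-L}$. The colourings that agree with $\tau$ on $\alpha$ have measure at least $2^{-L}$, so one of them survives.
\end{proof}

Fix this set $Y^*$. It does not depend on the path $x$.

\subsection{Pivots}
\label{sec:pivots}

For an observable $g$, a pattern $\tau$ and a partial path $\alpha$, define
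\[
\phi_{g,\tau}(\alpha)=\min\{g(y): y\in Y^*\text{ agrees with }\tau\text{ on }\alpha\}.
\]
Enlarging $\alpha$ cannot decrease this value.

\begin{definition}[Pivot]
A \emph{pivot} is a triple $(i,g,\tau)$ of a layer $i\in[L]$, an observable and a pattern. It \emph{occurs} at $x\in X$ if $\phi_{g,\tau}(x)>\phi_{g,\tau}(x\setminus\{x_i\})$.
\end{definition}

\begin{lemma}
\label{lem:flip}
Let $\tau$ and $\tau'$ differ only in coordinate $i$. If $\phi_{g,\tau}(x)\ne\phi_{g,\tau'}(x)$, then $(i,g,\tau)$ or $(i,g,\tau')$ occurs at $x$.
\end{lemma}

\begin{proof}
Both $\phi_{g,\tau}(x\setminus\{x_i\})$ and $\phi_{g,\tau'}(x\setminus\{x_i\})$ equal the smaller of the two values.
\end{proof}

We next show that there are few minimal ways to raise $\phi_{g,\tau}$. Fix $g$, $\tau$ and $\alpha$, and write $\phi=\phi_{g,\tau}$. A partial path $\beta$ that uses no layer of $\alpha$ is \emph{critical} if $\phi(\alpha\cup\beta)>\phi(\alpha)$, while $\phi(\alpha\cup\beta')=\phi(\alpha)$ for every proper subset $\beta'$ of $\beta$. A critical partial path is nonempty.

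\begin{lemma}
\label{lem:critical}
For every set $B$ of layers not used by $\alpha$, at most $K^{|B|}$ critical partial paths use exactly the layers in $B$.
\end{lemma}

\begin{proof}
Suppose the family $\mathcal C$ of these critical partial paths is larger. Choose an inclusion-maximal partial path $\zeta$, using only layers of $B$, that is contained in more than $K^{|B|-|\zeta|}$ members of $\mathcal C$. The empty set is a candidate, so $\zeta$ exists. We have $|\zeta|<|B|$, since otherwise at most one member would contain it.

Let $\calH=\{\beta\setminus\zeta:\zeta\subseteq\beta\in\mathcal C\}$. By maximality, every nonempty $\sigma$ is contained in at most $K^{|B|-|\zeta|-|\sigma|}\le|\calH|K^{-|\sigma|}$ members of $\calH$. For uniform $y\in Y$, the set $\bigcup_{i\in[L]}\{v\in V_i:y(v)=\tau_i\}$ is a uniformly random subset of $V_1\cup\dots\cup V_L$. So by Lemma \ref{lem:spread}, the colourings that agree with $\tau$ on no member of $\calH$ have measure at most $\eta$.

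Since $\zeta$ is a proper subset of a critical partial path, $\phi(\alpha\cup\zeta)=\phi(\alpha)$. Hence
\[
\{y\in Y^*: g(y)=\phi(\alpha),\ y\text{ agrees with }\tau\text{ on }\alpha\cup\zeta\}
\]
is nonempty. By Lemma \ref{lem:clean} its measure exceeds $\eta$. One of its elements therefore agrees with $\tau$ on a member $\beta\setminus\zeta$ of $\calH$. This gives $\phi(\alpha\cup\beta)\le\phi(\alpha)$, contradicting the criticality of $\beta$.
\end{proof}

Whether a pivot in layer $i$ occurs can depend on all of $x$, so pivots in different layers need not be independent. They nevertheless satisfy a product bound.

\begin{lemma}
\label{lem:joint}
Let $W$ be any set of pivots with pairwise distinct layers. For uniform $x\in X$, the probability that all pivots of $W$ occur at $x$ is at most $\delta^{|W|}$.
\end{lemma}

\begin{proof}
Call this event $\mathcal E$. For a partial path $\alpha$, let $u(\alpha)$ be the number of pivots of $W$ whose layer is not used by $\alpha$. We prove
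\[
\Pr[\mathcal E\mid x\supseteq\alpha]\le\delta^{u(\alpha)}
\]
by downward induction on $|\alpha|$. The lemma is the case $\alpha=\emptyset$. The bound is trivial if $u(\alpha)=0$, and in particular if $|\alpha|=L$.

Otherwise fix $(i,g,\tau)\in W$ with layer $i$ not used by $\alpha$. If $x\supseteq\alpha$ and $\mathcal E$ holds, then
\[
\phi_{g,\tau}(\alpha)\le\phi_{g,\tau}(x\setminus\{x_i\})<\phi_{g,\tau}(x).
\]
So $x\setminus\alpha$ contains a partial path $\beta$ that is critical for $g$, $\tau$ and $\alpha$. A given $\beta$ lies in $x$ with conditional probability $m^{-|\beta|}$, and $u(\alpha\cup\beta)\ge u(\alpha)-|\beta|$. We sum over the nonempty sets $B$ of unused layers and apply Lemma \ref{lem:critical}, the induction hypothesis and $\delta\le1$:
\[
\Pr[\mathcal E\mid x\supseteq\alpha]
\le\sum_{B\ne\emptyset}\Big(\frac Km\Big)^{|B|}\delta^{u(\alpha)-|B|}
\le\delta^{u(\alpha)}\Big(\Big(1+\frac1{2L}\Big)^L-1\Big)
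\le\delta^{u(\alpha)}. \qedhere
\]
\end{proof}

\subsection{Analysis of the Program}
\label{sec:analysis}

Fix $x\in X$. A pattern $\tau$ is \emph{separated} at time $j$ if there are $y\in Y^*$ with $y(x)=\tau$ and a register $a$ such that $r_{j,a}(P_x)>r_{j,a}(G_y)$. By \eqref{eq:rank}, this holds exactly when
\begin{equation}
\label{eq:sep}
\phi_{g_{j,a},\tau}(x)<\theta_{j,a}(x)\quad\text{for some }a .
\end{equation}
At time $0$ no pattern is separated. At time $T$ every pattern is separated, by the second part of Lemma \ref{lem:clean} and the correctness of the program.

Divide the layers $1,\dots,L$ into $2^d$ \emph{blocks} of $\ell$ consecutive layers. For a block $D$, let $\calP_D$ be the set of patterns that are $1$ on all layers before $D$ and $0$ on all layers after $D$. We identify $\calP_D$ with the cube $\{0,1\}^\ell$. An \emph{interval} $I$ is a union of consecutive blocks, and $\calP_I$ is the union of their sets $\calP_D$.

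At a given time, $I$ is \emph{empty} if no pattern of $\calP_I$ is separated, \emph{full} if all are, and \emph{mixed} otherwise. It is \emph{swept} during a range of times $E$ if it is empty at some time in $E$ and full at a later time in $E$. For every $x$, the interval $[L]$ is swept during $[0,T]$.

The next two lemmas show that both being mixed and being swept in one step require pivots.

\begin{lemma}
\label{lem:mixed}
If $I$ is mixed at time $j$, then some pivot $(i,g_{j,a},\tau)$ occurs at $x$, where $a\in[S]$, $i$ lies in a block $D\subseteq I$, and $\tau\in\calP_D$. For fixed $I$ and $j$ there are at most $L\,2^\ell S$ pivots of this form.
\end{lemma}

\begin{proof}
The cubes of two consecutive blocks have a pattern in common. So some cube $\calP_D$ with $D\subseteq I$ contains a separated and an unseparated pattern. It then contains two such patterns $\tau,\tau'$ that differ in just one coordinate $i\in D$. By \eqref{eq:sep}, $\phi_{g_{j,a},\tau}(x)\ne\phi_{g_{j,a},\tau'}(x)$ for some $a$. Now apply Lemma \ref{lem:flip}.
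\end{proof}

\begin{lemma}
\label{lem:step}
Suppose a block $D$ is empty at time $j-1$ and full at time $j$. Then there are a node $\nu$ of query $j$ and $w$ pivots of the form $(i,g'_{j,\nu},\tau)$, with distinct layers $i\in D$ and with patterns $\tau\in\calP_D$, that all occur at $x$.
\end{lemma}

\begin{proof}
Since $D$ is empty at time $j-1$,
\begin{equation}
\label{eq:dom}
r_{j-1}(P_x)\le r_{j-1}(G_y)\quad\text{for all }y\in Y^*\text{ with }y(x)\in\calP_D .
\end{equation}
Since $D$ is full at time $j$, for each $\tau\in\calP_D$ there is a $y\in Y^*$ with $y(x)=\tau$ and $r_j(P_x)\not\le r_j(G_y)$. The update is nondecreasing, so for this $y$,
\begin{equation}
\label{eq:answers}
b_j(P_x)=1\quad\text{and}\quad b_j(G_y)=0 .
\end{equation}

Let $\nu_0,\dots,\nu_z$ be a path in the query from the start node to the end node, along wires that are on in the run on $P_x$. For $0\le q\le z$ define
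\[
f_q(\tau)=\phi_{g'_{j,\nu_q},\tau}(x)\qquad(\tau\in\calP_D).
\]
Then $f_0\equiv1$, and $f_z\equiv0$ by \eqref{eq:answers}. If some $f_q$ depends on at least $w$ coordinates, Lemma \ref{lem:flip} gives the required pivots. Suppose that none does. Let $\Lambda=\Lambda_{2w}$ be the measure of Lemma \ref{lem:design} on the cube $\calP_D$. We claim that $\Lambda(f_q-f_{q-1})=0$ for every $q\in[z]$.

If the wire from $\nu_{q-1}$ to $\nu_q$ is on in the run on $G_y$, then $g'_{j,\nu_{q-1}}(y)=g'_{j,\nu_q}(y)$. Hence $f_{q-1}(\tau)=f_q(\tau)$ whenever this wire is on for all $y\in Y^*$ with $y(x)=\tau$. There are three cases.
\begin{enumerate}
\item The wire is labelled by a function of the registers. By \eqref{eq:dom} it is on for all these $y$, for every $\tau\in\calP_D$. So $f_q=f_{q-1}$.
\item The wire is labelled by $(x_i,x_{i+1})$, and $i$ and $i+1$ are not both in $D$. If $\tau$ is in the support of $\Lambda$, its restriction to $D$ begins with $1$ and ends with $0$, so $\tau_i=\tau_{i+1}$. Thus $f_q=f_{q-1}$ on the support of $\Lambda$.
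\item The wire is labelled by $(x_i,x_{i+1})$ with $i,i+1\in D$. Then $f_q-f_{q-1}$ vanishes unless $(\tau_i,\tau_{i+1})=(1,0)$, and it depends on at most $2w$ coordinates. Lemma \ref{lem:design} applies.
\end{enumerate}
This proves the claim. Summing over $q$ gives $0=\Lambda(f_z)-\Lambda(f_0)=-1$, a contradiction.
\end{proof}

We now let $x$ vary. A \emph{certificate} for an interval $I$ is a set of pivots whose layers are distinct and lie in $I$. It \emph{occurs} at $x$ if all its pivots do. The \emph{weight} of a family $\calW$ of certificates is $\sum_{W\in\calW}\delta^{|W|}$. By Lemma \ref{lem:joint}, the weight bounds the probability that some member of $\calW$ occurs.

\begin{lemma}
\label{lem:sweep}
Let $0\le h\le d$, let $I$ be an interval of $2^h$ blocks, and let $E=[j_0,j_1]\subseteq[0,T]$ with $j_1-j_0\le M^h$. There is a family $\calW(I,E)$ of certificates for $I$, of weight at most $1/(4M^2)$, such that for every $x$ at which $I$ is swept during $E$, some member of $\calW(I,E)$ occurs.
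\end{lemma}

\begin{proof}
We use induction on $h$. If $j_0=j_1$, take the empty family. Otherwise, for $h=0$, take all sets of $w$ pivots of the form described in Lemma \ref{lem:step}, with $j=j_1$. There are at most $Q(\ell\,2^\ell)^w$ of them, so the weight is at most $1/(4M^2)$ by \eqref{eq:params}.

Let $h\ge1$. Divide $E$ into at most $M$ consecutive ranges of length at most $M^{h-1}$, with neighbouring ranges sharing an endpoint. There are at most $M+1$ endpoints. For a half $I'$ of $I$, let $\calW'$ consist of
\begin{enumerate}
\item the members of $\calW(I',E')$, for each of these ranges $E'$, and
\item the single pivots listed in Lemma \ref{lem:mixed} for $I'$, at each endpoint.
\end{enumerate}
By induction and \eqref{eq:params}, the weight of $\calW'$ is at most
\[
\frac{M}{4M^2}+(M+1)L\,2^\ell S\,\delta\le\frac1{4M}+\frac1{4M}=\frac1{2M}.
\]

Suppose $I$ is empty at time $j\in E$ and full at a later time $j'\in E$. Then the same is true of $I'$. We show that a member of $\calW'$ occurs. If $I'$ is mixed at some endpoint, this follows from Lemma \ref{lem:mixed}. Otherwise list $j$, the endpoints strictly between $j$ and $j'$, and $j'$ in order. At each listed time $I'$ is empty or full. So it is empty at one listed time and full at the next. These two times lie in a common range $E'$. Thus $I'$ is swept during $E'$, and a member of $\calW(I',E')$ occurs.

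Define $\calW''$ in the same way for the other half, and put
\[
\calW(I,E)=\{W'\cup W'':W'\in\calW',\ W''\in\calW''\}.
\]
The halves are disjoint, so these are certificates for $I$. One of them occurs whenever $I$ is swept during $E$, and the weight is at most $(1/(2M))^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k=n/S$, so that $\log^3 n\le k\le n$, and suppose that $\log T<\frac1{200}\log^2k$. Let $L$ be the largest power of two that is at most $k^{1/20}$. For large $n$ we have $L=\ell\,2^d$ with $d\ge1$. Put
\[
m=\lfloor(n-2)/L\rfloor,\qquad M=\lfloor k^{1/5}\rfloor .
\]
The implied constants below may depend on $c$, and hence on $w$ and $\ell$. Since $\log k=O(L)$, we have $\log T=O(L\log n)$. Therefore
\[
\log(1/\eta)=O(L\log n),\qquad K=O(L^2\log n),\qquad \delta=O(L^4\log n/n).
\]
Using $\log n\le k^{1/3}$,
\[
8M^2L\,2^\ell S\,\delta=O\Big(\frac{M^2L^5\log n}{k}\Big)=O\big(k^{\frac25+\frac14+\frac13-1}\big)=O(k^{-1/60}).
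\]
Also $L^4\le n^{1/5}$, so $\ell\,2^\ell\delta\le n^{-1/2}$ for large $n$, and
\[
Q(\ell\,2^\ell\delta)^w\le n^{c-w/2}=\frac1n\le\frac1{4M^2}.
\]
Thus \eqref{eq:params} holds for large $n$. Finally,
\[
\log(M^d)=\Big(\frac{\log k}{5}-O(1)\Big)\Big(\frac{\log k}{20}-O(1)\Big)\ge\frac{\log^2k}{200}>\log T .
\]
Apply Lemma \ref{lem:sweep} with $h=d$, $I=[L]$ and $E=[0,T]$. Together with Lemma \ref{lem:joint}, it shows that $[L]$ is swept during $[0,T]$ for at most a $1/(4M^2)$ fraction of all $x$. But it is swept for every $x$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undirected}]
Regard $P_x$ as undirected, and let $G_y$ join two vertices of consecutive layers exactly when they have the same colour. Then $s$ and $t$ are not connected in $G_y$. The preceding proof used the edges of $G_y$, and the particular value of $\ell$, only in Lemma \ref{lem:step}.

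Take $\ell=1$. The block $D=\{i\}$ has the two patterns $1^{i-1}0^{L-i+1}$ and $1^i0^{L-i}$. The only edge of $P_x$ missing from $G_y$ is $\{x_{i-1},x_i\}$ for the first pattern and $\{x_i,x_{i+1}\}$ for the second. If $D$ were swept in one step of a plain program, then by \eqref{eq:answers} the edge read in that step would equal both of these edges. So this never happens, and the case $h=0$ of Lemma \ref{lem:sweep} holds with the empty family. The rest of the proof is unchanged.
\end{proof}

\section{The Matching Upper Bound}
\label{sec:upper}

We use the procedure of \cite{BBRS98} for short paths. That paper chooses the vertices to remember by inspecting the input. To keep the circuit monotone we try a fixed list of choices instead.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\kappa$ be a power of two with $2\ln n\le\kappa\le n$. Partition the vertices into $\kappa$ groups of size at most $\lceil n/\kappa\rceil$. The procedure $\mathrm{Short}_h(A,B)$ takes an array of marks on a group $A$. In a separate array for a group $B$, it marks every vertex that is within distance $2^h$ of a marked vertex of $A$.

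For $h=0$ this takes $O(n^2)$ monotone gates. For $h\ge1$, go through all groups $U$. For each one, clear a temporary array on $U$ and run $\mathrm{Short}_{h-1}(A,U)$ and then $\mathrm{Short}_{h-1}(U,B)$. For $h=\log\kappa$ this is a monotone circuit of size $n^{O(1)}(2\kappa)^{\log\kappa}$ and width $O((n/\kappa)\log\kappa)$.

Given a set $\Gamma$ of vertices containing $s$ and $t$, keep one mark for each vertex of $\Gamma$, with only $s$ marked initially. Repeat the following $n$ times. For every pair of groups $A,B$, run $\mathrm{Short}_{\log\kappa}(A,B)$ from the marked vertices of $\Gamma\cap A$, and add the resulting marks to $\Gamma\cap B$. Only vertices reachable from $s$ are marked. Moreover, $t$ is marked if the graph contains an $s$-$t$ path that has no $\kappa$ consecutive vertices outside $\Gamma$.

Call $\Gamma$ \emph{good} for a simple $s$-$t$ path if the path has this property and $|\Gamma|\le8n\ln n/\kappa+2$. Put each vertex other than $s$ and $t$ in $\Gamma$ independently with probability $2\ln n/\kappa$. For a fixed path, the first condition fails with probability at most $n\cdot n^{-2}$, and the second with probability at most $1/4$. So for $n\ge4$, $\Gamma$ is good with probability at least $1/2$. There are at most $n^n$ simple $s$-$t$ paths on the vertex set. Hence there is a list of at most $\lceil n\log n\rceil+1$ sets, all within the size bound, that contains a good set for every path.

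Run the above computation for each set in the list, reusing the space, and output the OR of the marks of $t$. The width is at most $C'n\log n/\kappa$ for a constant $C'$. Let $\kappa$ be the least power of two that is at least $C'n\log n/S$. With $C=2C'$, the assumptions on $S$ give $2\ln n\le\kappa\le n$ for large $n$, and $\log\kappa=O(\log(n/S))$. The width is at most $S$ and the size is $n^{O(1)}2^{O(\log^2(n/S))}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
Convert a circuit of size $T$ and width $S$ into a plain program. By Theorem \ref{thm:main}, either $S+2>n/\log^3n$ or $\log^2(n/(S+2))=O(\log T)$. This gives both lower bounds, and with them the separations. For the upper bound, take $S=n/2^{\sqrt{\log n}}$ in Theorem \ref{thm:upper}.
\end{proof}

\end{document}
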